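# Busemann G-spaces are topological manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Busemann G-space is a finite-dimensional topological manifold. This answers the two questions on the topology of G-spaces that Busemann posed in 1955. No curvature, convexity or dimension hypothesis is used.

## 1. Introduction

A *G-space* is a proper geodesic metric space $(X,d)$ with the following two properties.

* **(E)** Each $o\in X$ has a radius $\rho>0$ such that, for distinct $x,y\in B(o,\rho)$, there is $z\ne y$ with $d(x,y)+d(y,z)=d(x,z)$.
* **(U)** If $x\neq y$, a point $z$ satisfying this equality is determined by $d(y,z)$.

Busemann [Bu] asked whether every G-space is finite-dimensional, and whether every finite-dimensional G-space is a manifold. See [HR] for a survey.

**Previous results.**

* G-spaces of dimension $n$ are manifolds for $n\le2$ (Busemann [Bu]), $n=3$ (Krakus [Kr]) and $n=4$ (P. Thurston [Th]). Thurston also showed that finite-dimensional G-spaces are ENR homology manifolds. (ENR means Euclidean neighbourhood retract.)
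* Finite-dimensionality was known when small balls are convex (Berestovskiĭ [Be1]) or uniformly stably starlike (Berestovskiĭ–Halverson–Repovš [BHR]).
* The manifold property was known in all dimensions under extra hypotheses. These include an upper curvature bound [Be2], Busemann nonpositive curvature [An], semiconvexity of squared distances (Fujioka–Gu [FG1]), and convexity of small balls (Fujioka–Gu [FG2]).

The paper [FG2], from August 2026, records both questions as open. It also constructs G-spaces that violate the convexity and starlikeness hypotheses.

**Main Theorem.** *Every G-space is a finite-dimensional topological manifold.*

The new content consists of three statements.

**Theorem A.** *Every G-space has finite covering dimension $n$ and is an ENR homology $n$-manifold.*

**Theorem B.** *If $n\ge5$, small punctured balls have the disjoint disks property: any two maps of a 2-disk can be approximated by maps with disjoint images.*

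**Theorem C.** *If $n\geq5$, small balls have Quinn index $1$. Hence they are resolvable, that is, they are proper cell-like images of $n$-manifolds.*

Edwards' recognition theorem then gives the Main Theorem (§6).

**Method and credit.** Our use of non-branching geodesics has a precedent in the structure theory of Kapovitch, Kell and Ketterer [KKK, §§3, 7] for RCD spaces with an upper curvature bound. They use non-branching to transport the homotopy type of links along geodesics, and show that a link in which every direction has an opposite is a sphere. They also compare nearby points by composing geodesic contractions towards two different centres.

Lemmas 3.1 and 2.1 loosely resemble these two mechanisms, without curvature bounds. Local translations, combined with equivariant stable homotopy, give Theorem A. Composing two geodesic moves makes a strict gain because of non-branching, and this drives Theorems B and C.

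The sheaf argument in §5 is modelled on microlocal sheaf theory [KS] and on the metric-ball kernels of [GKS, PS]. Witt groups of sheaves were studied by Woolf [Wo]; see also Ranicki–Weiss [RW]. Categories generated by continuous images of polyhedra also occur in OpenAI's work on the Hilbert–Smith conjecture, as described in [X, §8.2.4].

## 2. Geodesics

Assume that $X$ is not a point. Fix $o\in X$ and rescale so that $\rho=100$. Put
$$B_\delta=B(o,\delta),\qquad \Omega=B_{10},\qquad S=\{x:d(o,x)=1\},\qquad d_z=d(z,\cdot).$$

For distinct $x,y\in\Omega$ there is a unique isometric embedding $\gamma_{xy}:[-30,30]\to X$ with $\gamma_{xy}(0)=x$ and $\gamma_{xy}(d(x,y))=y$. We call it a *line*. Existence follows from (E) and completeness. Uniqueness outside $[0,d(x,y)]$ is (U). Uniqueness inside follows by applying (U) to the pair $\gamma_{xy}(-1),x$.

The same reasoning shows that $z\in\Omega$ lies on $\gamma_{xy}$ exactly when one of the triangle inequalities for $x,y,z$ is an equality. Consequently, lines sharing two points of $\Omega$ have the same trace in $\Omega$. By Arzelà–Ascoli, $\gamma_{xy}$ depends continuously on $(x,y)$.

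Thus small balls are open cones over their boundary spheres. Since $o$ is arbitrary, $X$ is locally contractible. So is $S$, being a retract of $B_2\setminus\{o\}$. The sphere $S$ carries the free involution $-x=\gamma_{ox}(-1)$.

Define reflections and midpoints by
$$s_x(y)=\gamma_{xy}(-d(x,y)),\qquad m(x,y)=\gamma_{xy}(d(x,y)/2),$$
extended continuously to $x=y$. Near $o$ put
$$y\oplus z=s_{m(o,y)}(s_o z),\qquad z\ominus y=s_o(s_{m(o,y)}z).$$
These operations are continuous. For $y,z$ sufficiently near $o$ they satisfy
$$y\oplus o=y,\quad o\oplus z=z,\quad (y\oplus z)\ominus y=z,\quad y\oplus(z\ominus y)=z.\tag{1}$$

For $\psi=\varepsilon d_z$ with $\varepsilon=\pm1$, the *descent line* of $\psi$ at $x\ne z$ is $c(t)=\gamma_{xz}(\varepsilon t)$. It satisfies $\psi(c(t))=\psi(x)-t$ for $|t|\le d(x,z)$.

**Lemma 2.1 (two moves).** *Let $x\in B_1$ and $z,z'\in B_2\setminus\{x\}$. Let $c,c'$ be the descent lines at $x$ of $\psi=\varepsilon d_z$ and $\psi'=\varepsilon'd_{z'}$, and suppose $c(1)\neq c'(-1)$. For $0\le\tau<\frac12\min(d_z(x),d_{z'}(x))$ there is a point $x_\tau$, continuous in $(x,z,z',\tau)$, with $d(x,x_\tau)\le2\tau$ and*
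$$\psi(x_\tau)<\psi(x),\qquad \psi'(x_\tau)<\psi'(x)\qquad\text{for }\tau>0.$$

*Proof.* Put $\omega=\psi'(x)+\tau-\psi'(c(\tau))\in[0,2\tau]$. If $\tau>0$ and $\omega=0$, the resulting triangle equality forces $c(\tau)=c'(-\tau)$. Then $c(t)=c'(-t)$ for all $t$, which is excluded. So $\omega>0$ for $\tau>0$.

From $c(\tau)$, follow the descent line of $\psi'$ for time $\tau-\omega/2$, and call the endpoint $x_\tau$. Then $\psi'(x_\tau)=\psi'(x)-\omega/2$. Since $\psi$ is 1-Lipschitz, $\psi(x_\tau)\le\psi(x)-\omega/2$. ∎

**Lemma 2.2.** *For distinct $x,y\in B_{1/4}$, the set $O=\{d_x<1<d_y\}$ has the homology of a point.*

*Proof.* Put $H=\{d_x<d_y<3\}$, $H'=H\cap\{d_x<1\}$ and $H''=H\cap\{d_y>1\}$. Then $H=H'\cup H''$ and $O=H'\cap H''$.

Moving towards $x$, or away from $y$, does not decrease $d_y-d_x$. The first motion contracts $H'$ to $x$. Moving each $w$ away from $y$ by up to $(3-d_y(w))/2$ shows that $H''\hookrightarrow H$ is a homotopy equivalence. By excision, $H_*(H',O)=H_*(H,H'')=0$. ∎

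## 3. Finite dimension

A *translation cone* is the open cone $C$ over a nonempty, compact, metrizable, locally contractible space $L$, with continuous operations near the vertex $o$ that satisfy (1). We call $L$ the *link*. Write $|x|$ for the radial coordinate and $tx$ for dilation, and put $D_a=\{|x|\le a\}$. Near $o$ we have $z\ominus o=z$, and $z\ominus y=o$ exactly when $z=y$.

The ball $B_1$ is a translation cone with link $S$. If $C$ is a translation cone, so is $C\times\mathbb R$. Its link is the suspension $\Sigma L$, which is the one-point compactification $C^+$.

We use the following classical fact [Br, §§II.17, III.1]. For a locally contractible metrizable compactum, Čech and singular cohomology agree and are finitely generated in each degree. Its singular homology is therefore finitely generated in each degree too.

**Lemma 3.1.** *$S$ has the integral homology of $S^{n-1}$ for some $n\ge1$.*

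*Proof.* First suppose that $S$ is $\mathbb F_2$-acyclic. By the Gysin sequence, the class $w\in H^1(S/\pm;\mathbb F_2)$ of the double cover has all its powers nonzero. But if $\{a_i\}$ is a finite $\frac12$-net in $S$, then $x\mapsto(d(x,a_i)-d(-x,a_i))_i$ is odd and nowhere zero. So $w$ is pulled back from a finite-dimensional projective space, a contradiction.

Next let $C=B_1$. Near $(o,o)\in C\times C$, consider the three homotopies sending $(y,z)$ to
$$(y,\ z\ominus ty),\qquad (y\oplus t(z\ominus y),\ z\ominus y),\qquad (z,\ ((1-t)z)\ominus y),\qquad 0\le t\le1.$$
At every time, only $(o,o)$ maps to $(o,o)$. Together they join the identity to $(y,z)\mapsto(z,\iota y)$, where $\iota y=o\ominus y$.

By the Künneth formula over any field, all homogeneous $a,b\in H_*(C,C\setminus o)=\widetilde H_{*-1}(S)$ satisfy
$$a\otimes b=\pm\, b\otimes\iota_*a.$$
Hence $\widetilde H_*(S)$ has total dimension at most one over every field, and exactly one over $\mathbb F_2$. Finite generation and universal coefficients finish the proof. ∎

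We do not yet know that $S$ has the homotopy type of a CW complex. So Lemma 3.1 does not by itself give a degree-one map to a sphere. The next proposition gives one after stabilization.

**Proposition 3.2.** *For some $k$, the link $L$ of $B_1\times\mathbb R^k$ admits maps $S^{N-1}\to L\to S^{N-1}$, where $N=n+k\geq 2$, whose composite has degree one.*

*Proof.* Let $C=B_1\times\mathbb R^k$ with $k\ge2$, so that its link is simply connected. Put $N=n+k$ and $Z=C^+$, based at $\infty$. By Hurewicz, some map $g:S^N\to Z$ represents a generator of $H_N(Z)$.

The degrees of the composites $\theta g$, for stable maps $\theta:Z\to S^N$, form a subgroup $\mu\mathbb Z$ with $\mu\geq0$. This subgroup is nonzero. Indeed, a generator of $\check H^N(Z)$ is pulled back from a finite polyhedron. By Serre's finiteness theorem, a nonzero multiple of that polyhedral class is induced by a stable map to $S^N$.

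After increasing $k$, we may choose an actual pointed map $\theta:Z\to S^N$ with $\deg\theta g=\mu$. Since $Z$ is the link of $C\times\mathbb R$, it suffices to prove that $\mu=1$.

Fix a prime $p$, and let $\Gamma=\mathbb Z/p$ permute $p$ factors cyclically. Write $(\mathbb R^N)^p=\mathbb R^N\oplus V$, where $V$ consists of the tuples with sum zero, and put $m=\dim V=N(p-1)$. The group $\Gamma$ acts freely on the unit sphere $S(V)$. Let $D(V)$ be the unit disk and $S^V=D(V)/S(V)$.

*Step 1. There are equivariant maps $\beta:S(V)\to C^p\setminus\Delta$ with image arbitrarily near the vertex, where $\Delta$ is the diagonal.*

By (1), the map
$$(y,z_2,\dots,z_p)\mapsto(y,y\oplus z_2,\dots,y\oplus z_p)$$
is a homeomorphism between neighbourhoods of the vertex, and it takes $C\times\{o\}$ to $\Delta$. The link of $C^{p-1}$ is simply connected by van Kampen, and has the homology of $S^{m-1}$ by Künneth. So the vertex has arbitrarily small neighbourhoods $W$ for which $W\setminus\Delta$ is $(m-2)$-connected.

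Interlace such neighbourhoods with invariant ones: $U_0\subset W_0\subset U_1\subset\dots\subset U_{m-1}$. The sphere $S(V)$ is a free $\Gamma$-complex of dimension $m-1$. Inductively map its $j$-skeleton equivariantly into $U_j\setminus\Delta$, extending over one cell in each orbit inside $W_{j-1}\setminus\Delta$.

*Step 2. There is an equivariant map $Z\wedge S^V\to Z^{\wedge p}$ whose restriction to the fixed sets is homotopic to $\mathrm{id}_Z$.*

Fix a small $a>0$. Take $\beta=(\beta_1,\dots,\beta_p)$ from Step 1 with much smaller image, and extend it conically over $D(V)$. Consider the equivariant map
$$D_a\times D(V)\to C^p,\qquad (y,v)\mapsto(y\oplus\beta_1(v),\dots,y\oplus\beta_p(v)).$$
It avoids the vertex when $|y|=a$, because $\beta$ is small. It avoids the vertex when $v\in S(V)$, because $z\mapsto y\oplus z$ is injective. Collapse the complement of a sufficiently small ball about the vertex, and rescale radially. This gives the required map, since $(y,0)\mapsto(y,\dots,y)$.

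Composing with $\theta^{\wedge p}$ gives an equivariant map $\Phi:Z\wedge S^V\to S^N\wedge S^V$. The equivariant self-map
$$\xi=\Phi\circ(g\wedge1):S^N\wedge S^V\to S^N\wedge S^V$$
has degree $\mu$ on the fixed sphere. Its total degree is divisible by $\mu^p$, because it factors through $\theta^{\wedge p}$.

*Step 3. The equivariant stable class of $\xi$ is divisible by $\mu$.*

Up to pointed equivariant homotopy, $\Phi$ factors as $\Phi'\circ(q\wedge1)$, where $q:Z\to P$ maps to a finite polyhedron with trivial action. To see this, regard the target of $\Phi$ as the unit sphere of an orthogonal representation. Take a fine finite open cover of $Z$ in which only one member contains $\infty$. Choose a point $z_i$ in each member, taking $\infty$ in that one. Let $q$ be a canonical map to the nerve $P$, and let $\Phi'((t_i),v)$ be the normalization of $\sum t_i\Phi(z_i,v)$. The normalized straight-line homotopy joins $\Phi'\circ(q\wedge1)$ to $\Phi$.

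The Segal–tom Dieck splitting [LMS, §V.11] gives an isomorphism of groups of stable maps
$$\{P,S^N\}^\Gamma\cong\{P,S^N\}\oplus\{P,S^N\wedge B\Gamma_+\},$$
natural in finite complexes $P$ with trivial action. Collapsing $B\Gamma$ to a point gives two natural homomorphisms to $\{P,S^N\}$. For $P=S^N$ they identify $\{S^N,S^N\}^\Gamma$ with $\mathbb Z^2$.

Since $[\xi]=(qg)^*[\Phi']$, each of its two coordinates is the degree on $g$ of a stable map $Z\to S^N$. Both coordinates therefore lie in $\mu\mathbb Z$, which proves Step 3.

Write $[\xi]=\mu\xi'$. Then $\xi'$ has degree $1$ on the fixed sphere and total degree divisible by $\mu^{p-1}$. For a $\mathbb Z/p$-equivariant self-map of a representation sphere, these two degrees are congruent modulo $p$. Thus $p\nmid\mu$. As $p$ was arbitrary, $\mu=1$. ∎

**Proposition 3.3.** *Let $C$ be a translation cone with maps $g_0:S^{N-1}\to L$ and $\theta_0:L\to S^{N-1}$, $N\ge2$, such that $\deg\theta_0g_0=1$. Then $\dim C\le2N$.*

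*Proof.* Fix a small $a>0$ and put $I=[0,1]$. Consider the following statement.

> $(*_j)$ For all compact sets $A\subset K\subset D_{a/2}$, every map from $\partial_j(K,A):=(A\times I^j)\cup(K\times\partial I^j)$ to $S^{2N}$ extends over $K\times I^j$.

By Alexandroff's characterization of dimension, $(*_0)$ says that $\dim D_{a/2}\le2N$. This suffices, since $C$ embeds in $D_{a/2}$. We will use Borsuk's homotopy extension theorem, by which extendability depends only on the homotopy class.

*Proof of $(*_N)$.* Replace $I^N$ by the closed unit ball $J\subset\mathbb R^N$, and write $\partial=\partial_N(K,A)$. Extend the given map to $f:D_a\times J\to\mathbb R^{2N+1}$, so that $|f|=1$ on $\partial$.

Cone $g_0$ to a map $g:J\to D_a$ with $|g(s)|=a|s|$. Cone $\theta_0$ to a map $\theta:C\to\mathbb R^N$. On $K\times J$ put
$$w(y,s)=\theta(g(s)\ominus y).$$
This vanishes only when $g(s)=y$.

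Fix a metric on $D_a$. Choose $\delta>0$ such that $|f(y,u)-f(z,u)|<1/3$ whenever $\operatorname{dist}(y,z)\le2\delta$. Choose $\lambda$ so large that $\lambda|w(y,s)|\ge1$ whenever $s\in\partial J$ or $\operatorname{dist}(y,g(s))\ge\delta$. Put
$$\Theta=\frac{\lambda w}{\max(1,\lambda|w|)}:K\times(J,\partial J)\to(J,\partial J).$$

On $K\times\partial J$, contracting $y$ to $o$ deforms $\Theta=w/|w|$ to $(y,s)\mapsto\theta_0g_0(s)$, which is homotopic to $(y,s)\mapsto s$. As $J$ is convex, $\Theta$ is homotopic to the projection as a map of pairs. Hence $f_1(y,s)=f(y,\Theta(y,s))$ and $f$ are homotopic as maps $\partial\to S^{2N}$.

The map $(s,u)\mapsto f(g(s),u)$ is defined on the $2N$-cell $J\times J$. By general position, it is within $1/3$ of a nowhere zero map $h:J\times J\to\mathbb R^{2N+1}$. Choose a continuous $\chi:K\times J\to[0,1]$ equal to $1$ where $\operatorname{dist}(y,g(s))\le\delta$ and to $0$ where this distance is at least $2\delta$. Put
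$$f_2=(1-\chi)f_1+\chi\,h(s,\Theta(y,s)).$$

Then $|f_2-f_1|\le2/3$. Where $\operatorname{dist}(y,g(s))\le\delta$, the map $f_2$ takes values of $h$. Elsewhere $\Theta\in\partial J$, so $|f_1|=1$. Thus $f_2$ is nowhere zero on $K\times J$, and $f_2/|f_2|$ is homotopic on $\partial$ to the given map. This proves $(*_N)$.

*Proof that $(*_{j+1})$ implies $(*_j)$ for $j<N$.* A given map on $\partial_j(K,A)$ extends over each $\{y\}\times I^j$, because $S^{2N}$ is $(2N-1)$-connected. It therefore extends over $K_y\times I^j$ for some closed neighbourhood $K_y$ of $y$ in $K$. By compactness, it suffices to combine extensions over $K_1\times I^j$ and $K_2\times I^j$ for closed $K_1,K_2\subset K$.

By $(*_{j+1})$, the two extensions are homotopic over $(K_1\cap K_2)\times I^j$, relative to the prescribed values. By homotopy extension, we can change the second to agree there with the first, keeping the prescribed values. Then they glue. ∎

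**Proof of Theorem A.** By Propositions 3.2 and 3.3, $B_1$ is finite-dimensional. Being locally compact and locally contractible, it is an ENR. By Lemma 3.1, its local homology at $o$ is that of $\mathbb R^n$.

By (1), every $y$ near $o$ has a pointed neighbourhood homeomorphic to one of $o$. Since $o$ was arbitrary and $X$ is connected, $n$ is constant. So $X$ is locally an ENR homology $n$-manifold, and hence locally of dimension $n$ [Br, §V.16]. As $X$ is separable, $\dim X=n$ and $X$ is an ENR. ∎

From now on $n\ge5$. Since $B_1\setminus\{o\}\cong S\times\mathbb R$, the sphere $S$ is an ENR homology $(n-1)$-manifold.

## 4. The disjoint disks property

We use a theorem of Daverman [Da, §26]. Suppose that in a locally compact ANR $Y$, every path and every map of a 2-disk can be approximated by maps with disjoint images. Then $Y\times\mathbb R$ has the disjoint disks property. We verify this hypothesis for $Y=S$.

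For $z\in S$ put $f=d_z|_S:S\to[0,2]$. It equals $0$ only at $z$ and $2$ only at $-z$.

**Lemma 4.1.** *There are homotopies $\Lambda_s^\pm:S\to S$, $0\le s\le1$, starting at the identity and fixing $z$ and $-z$, such that*
$$f(\Lambda^-_sx)<f(x)<f(\Lambda^+_sx)\qquad\text{for }s>0,\ x\notin\{z,-z\}.$$
*For $0<t<2$, the sets $\{f<t\}$ and $\{f>t\}$ are weakly contractible.*

*Proof.* For $x\notin\{z,-z\}$, put $\tau=\frac s2\min(f(x),2-f(x))$ and $y=\gamma_{xz}(\mp\tau)$, and define $\Lambda^\pm_sx=\gamma_{oy}(1)$. The first move changes $d_z$ by exactly $\pm\tau$. The second move has length $|d(o,y)-1|\le\tau$.

Equality with $\tau>0$ would put $o$ on the line through $x$ and $z$, forcing $x\in\{z,-z\}$. This proves the strict inequalities. The homotopies extend continuously to $z$ and $-z$, since the displacement is at most $2\tau$.

The map $\Lambda_1^-$ decreases $f$ by a definite amount on each compact subset of $S\setminus\{z,-z\}$. So its iterates deform any compact subset of $\{f<t\}$, within $\{f<t\}$, into an arbitrarily small neighbourhood of $z$. Local contractibility then contracts it in $\{f<t\}$. The set $\{f>t\}$ is treated in the same way with $\Lambda^+$. ∎

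Call the sets $\{f<t\}$ *caps*. They form a neighbourhood basis at $z$.

**Lemma 4.2.** *For $0<t<2$, the level set $T=\{f=t\}$ is arcwise connected.*

*Proof.* Let $W\subset S$ be open with $H_1(W)=0$. Suppose that $x,y\in T\cap W$ are joined by paths $\alpha_+,\alpha_-$ in $W$ whose interiors lie in $\{f>t\}$ and $\{f<t\}$ respectively. We claim that $x$ and $y$ lie in one component of $T\cap\overline W$.

Otherwise there is a continuous $\chi:S\to\mathbb R$ taking only the values $\pm1$ on $T\cap\overline W$, with $\chi(x)\ne\chi(y)$. The map $(f-t,\chi):W\to\mathbb R^2\setminus\{0\}$ then has winding number $\pm1$ on the loop $\alpha_+\alpha_-^{-1}$. This contradicts $H_1(W)=0$.

For $W=S$, Lemma 4.1 supplies such paths for all $x,y\in T$. So $T$ is connected.

Now let $W$ be a small cap centred at $x\in T$. Choose $s>0$ so that both tracks $\Lambda^\pm_{[0,s]}(x)$ lie in $W$. For $y\in T$ near $x$, the tracks of $y$ also lie in $W$, and $\Lambda_s^\pm y$ can be joined to $\Lambda_s^\pm x$ inside $W\cap\{\pm(f-t)>0\}$. By the claim, the component of $x$ in $T\cap\overline W$ is a neighbourhood of $x$ in $T$.

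Thus $T$ is a locally connected continuum, and hence arcwise connected. ∎

**Lemma 4.3.** *If $A$ is an arc in $T$, every map $D^2\to S$ can be approximated by maps missing $A$.*

*Proof.* For any cap $W$, duality gives
$$H_j(W,W\setminus A)\cong H_c^{n-1-j}(A\cap W)=0\qquad(j\le2),$$
since $n\geq5$. So $W\setminus A$ is nonempty and path connected, and $H_1(W\setminus A)=0$.

Let $W'$ be an open neighbourhood of $a\in A$. Choose $s>0$, and then a cap $W$ centred at $a$, such that
$$\Lambda^\pm_{[0,s]}(W)\subset W',\qquad \pm(f-t)>0\ \text{ on }\Lambda_s^\pm(W).$$
Let $O_\pm$ be the open set of $x\in W$ whose track $\Lambda^\pm_{[0,s]}(x)$ misses $A$. It contains every $x\in W\setminus A$ with $\pm(f(x)-t)\ge0$. Hence $W\setminus A=O_+\cup O_-$.

Every loop in $O_\pm$ is null-homotopic in $W'\setminus A$. Indeed, move it along the tracks, and then apply $\Lambda_s^\pm$ to a null-homotopy in $W$.

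Consider the graph whose vertices are the components of $O_+$ and of $O_-$, and whose edges are the components of $O_+\cap O_-$. By van Kampen, its fundamental group is the quotient of $\pi_1(W\setminus A)$ by the normal closure of the loops in $O_+$ and $O_-$. This quotient is free and has trivial abelianization, so it is trivial. Therefore every loop in $W\setminus A$ contracts in $W'\setminus A$.

We have shown that $S\setminus A$ is dense in $S$. By compactness, nearby points in it are joined by small paths in it, and small loops in it bound small singular disks in it. Triangulate $D^2$ finely, and replace the given map successively on vertices, edges and triangles. ∎

**Proof of Theorem B.** Let $x,y\in S$ with $0<d(x,y)<1$. Join them by a path in the cap of radius $2d(x,y)$ about $x$. Some point $z$ on this path is equidistant from $x$ and $y$. By Lemma 4.2, $x$ and $y$ are joined by an arc in a level set of $d_z|_S$. This arc has diameter at most $4d(x,y)$.

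Every path in $S$ can therefore be approximated by a path in a finite union of such arcs. By Lemma 4.3, a disk can be moved off these arcs one at a time, each move being small enough to preserve the earlier disjointness. Daverman's theorem now applies to $S\times\mathbb R\cong B_1\setminus\{o\}$. ∎

## 5. The Quinn index

We show that, after inverting $2$, the constant sheaf generates the Witt group of germs of sheaves at $o$. It will follow that the Quinn index is a unit of $\mathbb Z[1/2]$.

### 5.1. Quoted results

Write $W^*$ for Balmer's Witt groups of a triangulated category with duality, **tensored with $\mathbb Z[1/2]$**. The categories to which we apply them are essentially small and $\mathbb R$-linear. They are obtained from derived or homotopy categories by taking subcategories, quotients and filtered colimits.

* **(W1)** A thick subcategory $\mathcal A\subset\mathcal T$ stable under duality gives a long exact sequence [Ba, BW]
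$$\cdots\to W^i(\mathcal A)\to W^i(\mathcal T)\to W^i(\mathcal T/\mathcal A)\to W^{i+1}(\mathcal A)\to\cdots.$$
* **(W2)** Let $\mathcal A\subset\mathcal T$ be a full triangulated subcategory that is stable under duality and *dense*, meaning that every object of $\mathcal T$ is a summand of an object of $\mathcal A$. Then $W^*(\mathcal A)\cong W^*(\mathcal T)$ [HS, Appendix A]. (Before $2$ is inverted, the relative terms are Tate cohomology groups of $\mathbb Z/2$.)

Let $\mathfrak B$ be the category of real vector spaces $\bigoplus_{x\in\mathbb Z^n}V_x$ with each $V_x$ finite-dimensional. Its morphisms are the linear maps of bounded propagation, and its duality is $V^\vee=\bigoplus V_x^*$. Give the homotopy category $K^b(\mathfrak B)$ the duality $V^\vee[-n]$.

Let $Y$ be an oriented ENR homology $n$-manifold with a proper map $\theta:Y\to\mathbb R^n$. Its compactly supported real cochains, with Poincaré duality, define its *bounded symmetric signature* $[Y,\theta]\in W^0(K^b(\mathfrak B))$.

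* **(Q1)** There is an isomorphism $\operatorname{sign}:W^0(K^b(\mathfrak B))\to\mathbb Z[1/2]$. For a smooth $n$-manifold $Y$, the number $\operatorname{sign}[Y,\theta]$ is the signature of a transverse point preimage, which is $\deg\theta$. This is the computation of the bounded $L$-theory of $\mathbb R^n$ [R2, FP].
* **(Q2)** Suppose that $n\ge5$, $Y$ is contractible and $\deg\theta=1$. Then $\operatorname{sign}[Y,\theta]$ is Quinn's index $I(Y)\in1+8\mathbb Z$, and $Y$ is resolvable if and only if $I(Y)=1$. This is Quinn's theorem [Qu1, Qu2] in its signature form; see [R1, §25 and Appendix C] and [BFMW, §3].

In (Q2), the resolution obstruction is the bounded surgery obstruction over $\mathbb R^n$ of a proper degree-one normal map $M\to Y$. Eight times this obstruction is the difference of the bounded signatures of $M$ and $Y$. The difficulty with the existence of normal maps raised in [HLWW] does not arise here, since a contractible $Y$ has trivial Spivak fibration.

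### 5.2. The signature of a self-dual sheaf

Sheaves have real coefficients, and $\mathbb D$ denotes Verdier duality. We use the standard operations on sheaves [KS, Chapters II–III]. For an ENR $Y$, let $\mathcal P(Y)\subset D^b(Y)$ be the thick subcategory generated by the complexes $Rh_*\mathbb R_E$, where $E$ is an ENR and $h:E\to Y$ is proper and continuous.

Every ENR is a proper retract of an oriented smooth manifold without boundary: embed it as a closed subset of a Euclidean space and double a suitable closed neighbourhood. So $\mathcal P(Y)$ is generated by those complexes for which $E$ is such a manifold. These are reflexive and self-dual up to shift.

Hence $\mathbb D[-n]$ is a duality on $\mathcal P(Y)$. It is compatible with open restriction and proper direct image. A proper map $h:M\to Y$ from an oriented ENR homology $n$-manifold defines a class $[Rh_*\mathbb R_M]\in W^0(\mathcal P(Y))$.

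**Lemma 5.1.** *There is a homomorphism $W^0(\mathcal P(\mathbb R^n))\to\mathbb Z[1/2]$ that sends each such class $[Rh_*\mathbb R_M]$ to $\operatorname{sign}[M,h]$.*

*Proof.* Let $\mathfrak B^\infty$ be defined like $\mathfrak B$, but with arbitrary vector spaces $V_x$.

Let $A$ be a c-soft sheaf on $\mathbb R^n$. For each open cell $\sigma$ of the unit cubical decomposition, lift $\Gamma_c(\sigma;A|_\sigma)$ linearly to sections compactly supported in the open star of $\sigma$. By induction over skeleta, $\Gamma_c(\mathbb R^n;A)$ is the direct sum of these lifts. Assigning each cell to one of its vertices gives $\Gamma_c(\mathbb R^n;A)=\bigoplus V_x$, with two properties:

1. The elements of $V_x$ are supported uniformly near $x$.
2. The nonzero components of any section lie uniformly near its support.

Any two decompositions with these properties are isomorphic in $\mathfrak B^\infty$ through the identity map. Sheaf maps induce morphisms in $\mathfrak B^\infty$.

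Short exact sequences of c-soft sheaves become split exact. Indeed, $\Gamma_c(U;-)$ is exact on them for each ball $U$, so each $V_x$ can be lifted with bounded support. A bounded acyclic complex of c-soft sheaves has c-soft cycle sheaves, so it becomes contractible. Bounded c-soft resolutions therefore define an exact functor
$$D^b(\mathbb R^n)\to K^b(\mathfrak B^\infty).$$

The Verdier dual of a c-soft sheaf $A$ is the flabby sheaf $U\mapsto\Gamma_c(U;A)^*$. Its compactly supported sections are the functionals of bounded support on $\Gamma_c(\mathbb R^n;A)$. They form the space $\bigoplus V_x^*$, and this decomposition again has properties 1 and 2. So the functor commutes with duality. It also commutes with the biduality maps, which are evaluation on both sides.

Let $h:M\to\mathbb R^n$ be a proper map from a smooth manifold of any dimension. Triangulate $M$ so that the images of the simplices have diameter at most one. Then $\mathbb R_M$ is built, by finitely many cones, from locally finite sums of constant sheaves on closed simplices. The direct image of such a sum is sent to a complex boundedly homotopy equivalent to one copy of $\mathbb R$ for each summand. That is an object of $\mathfrak B$.

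Hence $\mathcal P(\mathbb R^n)$ maps into the thick closure of $K^b(\mathfrak B)$, to which $\operatorname{sign}$ extends by (W2). For an oriented homology $n$-manifold $M$, the functor sends $Rh_*\mathbb R_M$ to the compactly supported cochains of $M$ with their Poincaré duality, as required. ∎

### 5.3. Germs and their directions

The contractible homology manifold $\Omega$ is orientable, so its dualizing complex is $\mathbb R_\Omega[n]$ [Br, Chapter V]. Let
$$\mathcal P_o=\varinjlim_{\delta\to0}\mathcal P(B_\delta)$$
be the category of germs at $o$. Let $\mathcal C\subset\mathcal P_o$ be the thick subcategory generated by the constant sheaf. Balls are contractible, so $\mathcal C$ is the bounded derived category of finite-dimensional real vector spaces. In particular, $W^0(\mathcal C)=\mathbb Z[1/2]\cdot[\mathbb R]$.

A *front* consists of a compact polyhedron $P$, a continuous map $f:P\to B_2\setminus\{o\}$ and a sign $\varepsilon$. We denote it by the function
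$$\varphi(x,u)=\varepsilon\,\bigl(d(x,f(u))-1\bigr)\quad\text{on }B_\delta\times P.$$
Its *direction set* is the compact set
$$\operatorname{dir}\varphi=\{\gamma_{o,f(u)}(\varepsilon):u\in P\}\subset S.$$
Note that $\operatorname{dir}(-\varphi)=-\operatorname{dir}\varphi$. With $\pi:B_\delta\times P\to B_\delta$ the projection, put
$$E_\varphi=R\pi_*\mathbb R_{\{\varphi\le0\}},\qquad F_\varphi=R\pi_*\mathbb R_{\{\varphi<0\}},$$
where the constant sheaves are extended by zero.

Radial motion about $f(u)$ shows that $\{\varphi\le0\}$ is a neighbourhood retract in $B_\delta\times P$, and hence an ENR. So $E_\varphi\in\mathcal P_o$. There is an exact triangle
$$F_{-\varphi}\to R\pi_*\mathbb R\to E_\varphi\xrightarrow{+1},\tag{2}$$
whose middle term lies in $\mathcal C$.

For open $U\subset S$, let $\mathcal G_U\subset\mathcal P_o$ be the thick subcategory generated by $\mathcal C$ and all $E_\varphi$ with $\operatorname{dir}\varphi\subset U$. Thus $\mathcal G_\emptyset=\mathcal C$. It suffices to use fronts for which $P$ is a closed oriented manifold. Indeed, any $P$ is a retract of such a manifold. Composing $f$ with the retraction preserves the direction set and exhibits $E_\varphi$ as a summand.

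For given fronts and sufficiently small $\delta$, we have two facts.

* **(D1)** For every open $Y\subset B_\delta\times P$, the inclusion $Y\cap\{\varphi<0\}\hookrightarrow Y\cap\{\varphi\le0\}$ is a homotopy equivalence.
* **(D2)** If $\operatorname{dir}(-\varphi)\cap\operatorname{dir}\varphi'=\emptyset$, then the inclusion $\{\varphi<0,\ \varphi'\le0\}\hookrightarrow\{\varphi\le0,\ \varphi'\le0\}$ of subsets of $B_\delta\times P\times P'$ is a homotopy equivalence.

For (D1), move $x$ along the descent line of $\varphi(\cdot,u)$. For (D2), use Lemma 2.1. Its hypothesis holds at $x=o$ for all parameters, and hence near $o$ by compactness. In both cases, move for a positive time that depends continuously on the point and is short enough to stay in the given open set. The homotopy preserves both sets and ends in the smaller one.

**Lemma 5.2 (duality).** $\mathbb D\,\mathcal G_U=\mathcal G_{-U}$.

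*Proof.* Let $P$ be a closed oriented $m$-manifold, and let $j$ be the inclusion of $\{\varphi<0\}$ in $B_\delta\times P$. By (D1), $Rj_*\mathbb R=\mathbb R_{\{\varphi\le0\}}$. Hence $\mathbb DF_\varphi\cong E_\varphi[n+m]$. Now use (2) and biduality. ∎

**Lemma 5.3 (generation).** $\mathcal G_S=\mathcal P_o$.

*Proof.* The category $\mathcal P_o$ is generated by the germs of $Rh_*\mathbb R_Q$, where $Q$ is a compact polyhedron and $h:Q\to B_{1/4}$ is continuous. Given such an $h$, put
$$E=\{(w,u)\in B_2\times Q: d(w,h(u))\le1\},\qquad e(w,u)=w.$$
By radial retraction, $E$ is a compact ENR. Define an exact functor $\Psi:D^b(B_2)\to D^b(B_{1/4})$ by
$$\Psi(A)=Rp_{1!}\bigl(\mathbb R_{\{d(x,w)<1\}}\otimes p_2^{-1}A\bigr),$$
where $p_1,p_2$ are the projections of $B_{1/4}\times B_2$. We claim that
$$\Psi(Re_*\mathbb R_E)\cong Rh_*\mathbb R_Q[-n].\tag{3}$$

By base change, the left side is the direct image with proper supports of the constant sheaf on
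$$\{(x,w,u):d(x,w)<1,\ d(w,h(u))\le1\}.$$
First project this set to the pairs $(x,u)$. The fibre is $B(x,1)\cap\overline B(h(u),1)$.

If $x\ne h(u)$, the complement of the fibre in $B(x,1)$ is acyclic by Lemma 2.2. By Poincaré duality, the inclusion of that complement in $B(x,1)$ induces an isomorphism on $H_c^*$. So $H_c^*$ of the fibre vanishes.

The direct image on $B_{1/4}\times Q$ is thus supported on the graph of $h$. There the fibres are the balls $B(h(u),1)$. Their inclusions in $B_2$ identify the direct image with the constant complex $R\Gamma_c(B_2;\mathbb R)=\mathbb R[-n]$ on the graph. Projecting to $B_{1/4}$ proves (3).

Since $E$ is a retract of a compact polyhedron, $Re_*\mathbb R_E$ lies in the thick subcategory generated by complexes $Rf_*\mathbb R_\sigma$, where $\sigma$ is a simplex and $f(\sigma)\subset B_2$ has diameter less than $1/2$. If $o\in f(\sigma)$, then $\Psi(Rf_*\mathbb R_\sigma)$ is the constant sheaf. Otherwise it is $F_\varphi$ for the front $(\sigma,f,+1)$. In both cases its germ lies in $\mathcal G_S$. The lemma follows from (3). ∎

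**Lemma 5.4 (orthogonality).** *Let $U,V\subset S$ be open, $A\in\mathcal G_U$ and $H\in\mathcal G_V$. Then $\operatorname{Hom}(A,H)=0$ in $\mathcal P_o/\mathcal G_{U\cap V}$.*

*Proof. Case 1: $U\cap V=\emptyset$.* By (2), we may take $A=F_\varphi$, where $P$ is a closed oriented $m$-manifold and $\operatorname{dir}(-\varphi)\subset U$. Since $\pi^!=\pi^{-1}[m]$, adjunction gives
$$\operatorname{Hom}_{\mathcal P_o}(F_\varphi,H[i])=\varinjlim_\delta H^{i+m}\bigl(\{\varphi<0\};\pi^{-1}H\bigr).$$
By the projection formula, the corresponding colimit for $\{\varphi\le0\}$ is $H^{i+m}((E_\varphi)_o\otimes H_o)$. Restriction therefore gives a natural transformation of cohomological functors of $H$,
$$\nu_H:H^{i+m}\bigl((E_\varphi)_o\otimes H_o\bigr)\to\operatorname{Hom}_{\mathcal P_o}(F_\varphi,H[i]).$$

For $H=\mathbb R$, it is an isomorphism by (D1). For $H=E_{\varphi'}$ with $\operatorname{dir}\varphi'\subset V$, it is an isomorphism by proper base change and (D2). Hence it is an isomorphism for every $H\in\mathcal G_V$.

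An element of the source of $\nu_H$ involves only finitely many classes in $H^*(H_o)$. Each such class is a germ of a morphism $\mathbb R[-j]\to H$. By naturality, every morphism $F_\varphi\to H$ in $\mathcal P_o$ factors through a finite sum of shifted constant sheaves.

A morphism in $\mathcal P_o/\mathcal C$ is a fraction $F_\varphi\to H'\leftarrow H$ whose second arrow has cone in $\mathcal C$. Then $H'\in\mathcal G_V$, so the first arrow factors through $\mathcal C$. The fraction is therefore zero.

*Case 2: general $U,V$.* We may take $A=E_\varphi$ with $\operatorname{dir}\varphi\subset U$. A morphism in the quotient is a fraction $E_\varphi\to H'\leftarrow H$ with $H'\in\mathcal G_V$. Since $H'$ is built from finitely many generators, $H'\in\mathcal G_{V_0}$ for some open $V_0$ with $\overline{V_0}\subset V$.

Triangulate $P$ finely. Write it as a union of subpolyhedra $P_1\cup P_2$ with
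$$\operatorname{dir}(\varphi|_{P_1})\subset U\cap V,\qquad \operatorname{dir}(\varphi|_{P_2})\subset S\setminus\overline{V_0}.$$
Let $A'$ be the fibre of the restriction $E_\varphi\to E_{\varphi|P_1}$. By excision, it is also the fibre of $E_{\varphi|P_2}\to E_{\varphi|P_1\cap P_2}$. So $A'\in\mathcal G_{S\setminus\overline{V_0}}$.

By Case 1, the composite $A'\to E_\varphi\to H'$ vanishes modulo $\mathcal C$. But $A'\to E_\varphi$ is invertible modulo $\mathcal G_{U\cap V}$. Hence the fraction is zero. ∎

### 5.4. The local Witt group

**Proposition 5.5.** *The map $W^*(\mathcal C)\to W^*(\mathcal P_o)$ is an isomorphism.*

*Proof.* Subdividing parameter polyhedra shows that $\mathcal G_U$ and $\mathcal G_V$ generate $\mathcal G_{U\cup V}$ as a thick subcategory. By Lemma 5.4, applied in both orders, the direct sum functor
$$(\mathcal G_U/\mathcal G_{U\cap V})\times(\mathcal G_V/\mathcal G_{U\cap V})\longrightarrow\mathcal G_{U\cup V}/\mathcal G_{U\cap V}\tag{4}$$
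is fully faithful with dense image.

Call an open set $U$ *good* if $U=-U$ and $W^*(\mathcal C)\to W^*(\mathcal G_U)$ is an isomorphism. Call it *split* if $U=V\sqcup(-V)$ with $V$ open.

Split sets are good. Indeed, apply (4) to $V$ and $-V$. By Lemma 5.2, duality exchanges the two factors on the left. So every symmetric object there is hyperbolic, for every shift of the duality. By (W2), $W^*(\mathcal G_U/\mathcal C)=0$, and (W1) applies.

If $U$, $V$ and $U\cap V$ are good, then so is $U\cup V$. Indeed, by (W1), both factors on the left of (4) have zero Witt groups. By (W2), so does the right side. Apply (W1) again.

The intersection of a split set with a symmetric open set is split. By induction on the number of sets, every finite union of split sets is good. Since the involution on the compact space $S$ is free, $S$ is such a union. Lemma 5.3 completes the proof. ∎

**Proof of Theorem C.** The space $B_1^+=\Sigma S$ is simply connected and has the homology of $S^n$. Choose a map $g:S^n\to B_1^+$ of degree one. For $\delta\le1$, the open set $M_\delta=g^{-1}(B_\delta)$ is a smooth oriented $n$-manifold, and it maps properly to $B_\delta$ with degree one.

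By Proposition 5.5, the germ of $[Rg_*\mathbb R_{M_1}]$ equals $b[\mathbb R]$ for some $b\in\mathbb Z[1/2]$. A Witt relation involves only finitely many objects and morphisms. So, for some $\delta>0$,
$$[Rg_*\mathbb R_{M_\delta}]=b\,[\mathbb R_{B_\delta}]\quad\text{in }W^0(\mathcal P(B_\delta)).$$

Since $\dim S=n-1$, Hopf's theorem gives a degree-one map $S\to S^{n-1}$. Coning it gives a proper degree-one map $\theta:B_\delta\to\mathbb R^n$. Apply $R\theta_*$ and Lemma 5.1 to the relation above. By (Q1) and (Q2),
$$1=b\cdot I(B_\delta).$$
Thus $I(B_\delta)$ is a unit of $\mathbb Z[1/2]$. It also lies in $1+8\mathbb Z$, so it equals $1$. By (Q2), $B_\delta$ is resolvable, and so is the homeomorphic ball $B_1$. ∎

## 6. Proof of the Main Theorem

By Theorem A, $X$ has finite dimension $n$. If $n\le4$, then $X$ is a manifold by [Bu, Kr, Th].

Let $n\ge5$. Edwards' theorem [Ed, Da, DH] states that a resolvable ENR homology $n$-manifold with the disjoint disks property is a topological manifold. Resolvability passes to open subsets. So, by Theorems B and C, $B_1\setminus\{o\}$ is an $n$-manifold.

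For $y\neq o$ near $o$, the map $z\mapsto y\oplus z$ takes a neighbourhood of $o$ homeomorphically onto a neighbourhood of $y$. Hence $o$ is a manifold point too. Since $o$ was arbitrary, $X$ is a topological $n$-manifold. ∎
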